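# The Caffarelli–Kohn–Nirenberg theorem up to the boundary of rough moving domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the three-dimensional Navier–Stokes equations with zero boundary values in a moving domain. The domain is only assumed to be Reifenberg flat in space and ½-Hölder continuous in time, with small constants. We construct suitable weak solutions for all finite-energy data. We prove that every suitable weak solution is Hölder continuous up to the boundary outside a closed set of one-dimensional parabolic Hausdorff measure zero. The previous bound for non-smooth boundaries, fixed or moving, was 5/3, under much stronger assumptions on the boundary.

## 1. Introduction

Let $\Omega_t$, $0\le t\le T$, be domains contained in a fixed ball of $\mathbb R^3$, and let $D=\{(x,t):0<t<T,\ x\in\Omega_t\}$. We study
$$\partial_tu+u\cdot\nabla u-\Delta u+\nabla\pi=f,\quad \operatorname{div}u=0\ \text{ in }D,\qquad u=0\ \text{ on }\partial\Omega_t. \tag{1.1}$$
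We write $\mathcal P^s$ for parabolic Hausdorff measure.

### Previous results

Caffarelli, Kohn and Nirenberg [CKN] proved that the interior singular set of a suitable weak solution is $\mathcal P^1$-null. This was extended to flat boundaries by Seregin [Se] and to fixed $C^2$ boundaries by Seregin, Shilkin and Solonnikov [SSS]. For less regular boundaries, the best results I know give only $\mathcal P^{5/3}(\Sigma)=0$ for the boundary singular set $\Sigma$.

* Breit [B1] treats fixed domains whose charts are small in the Lipschitz norm and in a Sobolev multiplier norm. This includes $W^{2-1/p,p}$ boundaries with $p>15/4$.
* Wang [Wa] treats fixed $W^{2-1/p,p}$ boundaries with $p>3$, which are $C^{1,1-3/p}$, and forces in $L^q$ with $q>5/2$.
* Breit [B2, Theorem 4.3, Corollary 4.4] treats moving boundaries given by a normal displacement $\eta$ of a smooth surface. He assumes $\eta\in C_t(B^s_{p,p}\cap W^{2,2}\cap C^1)$ with $p>15/4$, $s>2-1/p$, and $\partial_t\eta\in L^3_tW^{1,q_0}$ with $q_0>2$.

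These three papers flatten the boundary and use maximal regularity. Their solutions are required to have integrable $\partial_tu$, $\nabla^2u$ and $\nabla\pi$.

### Setting

Let $d(x,t)=\operatorname{dist}(x,\Omega_t^c)-\operatorname{dist}(x,\Omega_t)$. We call $D$ **$(\delta,R_0)$-flat** if the following two conditions hold.

**(F1)** For all $t$, $x\in\partial\Omega_t$ and $0<r\le R_0$ there is a unit vector $\nu$ with
$$\{y\in B_r(x):(y-x)\cdot\nu>\delta r\}\subset\Omega_t\cap B_r(x)\subset\{y:(y-x)\cdot\nu>-\delta r\}.$$

**(F2)** $|d(x,t)-d(x,s)|\le\delta|t-s|^{1/2}$ for all $x$, whenever $|t-s|\le R_0^2$.

Condition (F1) is Reifenberg flatness. It allows $C^1$ domains, Lipschitz domains with small constant, and some domains with fractal boundary.

For $z=(x,t)$ put $I_r(t)=(t-r^2,t+r^2)$ and $Q_r(z)=B_r(x)\times I_r(t)$. We call $Q_r(z)$ *admissible* if $r\le R_0$ and $\overline{I_r(t)}\subset(0,T)$. In that case we call $Q_{r/40}(z)$ a *small cylinder*. Functions on $D$ are extended by zero. In mixed norms the time exponent comes first.

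A *test field* is a field $\psi\in C^1(\mathbb R;W^{1,4}(\mathbb R^3))$ with compact support in $D$. Let $b\in L^2(0,T;L^1(\mathbb R^3))$. A *Stokes solution with force $b$* is a solenoidal field $u\in L^\infty(0,T;L^2(\mathbb R^3))\cap L^2(0,T;H^1(\mathbb R^3))$, vanishing outside $D$, such that
$$\Lambda(\psi):=\iint -u\cdot\partial_t\psi+\nabla u:\nabla\psi-b\cdot\psi$$
vanishes for all solenoidal test fields. By mollification, it suffices to check smooth ones. A *weak solution* of (1.1) is a Stokes solution with $b=f-u\cdot\nabla u$.

The formula $\Pi(\operatorname{div}\psi):=\Lambda(\psi)$ defines the pressure as a functional. We call $\pi\in L^{3/2}(D\cap Q)$ a *pressure function in $Q$* if $\Lambda(\psi)=\iint\pi\operatorname{div}\psi$ for all test fields supported in $D\cap Q$. We do not assume that one exists.

Proposition 6 shows that $\Pi(u\cdot\nabla\zeta)$ is canonically defined for every weak solution. It equals $\iint\pi\,u\cdot\nabla\zeta$ when there is a pressure function. We call a weak solution **suitable** if
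$$\iint\zeta|\nabla u|^2\le\iint\Big(\tfrac12|u|^2(\partial_t\zeta+\Delta\zeta+u\cdot\nabla\zeta)+\zeta f\cdot u\Big)+\Pi(u\cdot\nabla\zeta) \tag{1.2}$$
for all smooth $\zeta\ge0$ compactly supported in a small cylinder. The support may meet the boundary. Thus solutions with pressure in $L^{3/2}$ that satisfy the usual local energy inequality up to the boundary are suitable. This includes those of [B2], whose pressure lies in $L^{5/3}$.

### Results

**Theorem 1.** *There are absolute constants $\delta_0,\varepsilon_0>0$ with the following property. Let $D$ be $(\delta_0,R_0)$-flat, let $f\in L^q(D)$ with $5/2<q<\infty$, and put $\alpha=\min\{1/20,\,2-5/q\}$.*

*(i) Let $u_0$ lie in the $L^2$-closure of the solenoidal fields in $C_c^\infty(\Omega_0)$. Then there is a suitable weak solution that satisfies the global energy inequality and $\operatorname{ess\,lim}_{t\to0}\|u(t)-u_0\|_2=0$.*

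*Now let $u$ be any suitable weak solution. Call $z\in\mathbb R^3\times(0,T)$ regular if $u$, extended by zero, is of class $C^{\alpha,\alpha/2}$ near $z$.*

*(ii) The point $z$ is regular if, on some admissible $Q_r(z)$, there is a pressure function with*
$$r^{-2}\iint_{D\cap Q_r(z)}\big(|u|^3+|\pi|^{3/2}\big)+r^{3-5/q}\|f\|_{L^q(Q_r(z))}<\varepsilon_0 .$$

*(iii) The point $z$ is regular if $\ \limsup_{r\to0}r^{-1}\iint_{Q_r(z)}|\nabla u|^2<\varepsilon_0$.*

*(iv) The set $\Sigma$ of non-regular points, interior and boundary, is relatively closed, and $\mathcal P^1(\Sigma)=0$.*

**Corollary 2.** *Let $\omega$ be the boundary of a smooth bounded domain, with unit normal $n$ and a tubular neighbourhood of width $L$. Let $\Omega_t$ be bounded by $\{y+\eta(t,y)n(y):y\in\omega\}$, where $\|\eta\|_\infty<L$. Theorem 1 applies in each of the following cases:*

*(a) $\eta\in C([0,T];C^1(\omega))$ and $\partial_t\eta\in L^2(0,T;L^\infty(\omega))$;*

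*(b) $\eta\in C([0,T];W^{2,2}(\omega))$ and $\partial_t\eta\in L^\infty(0,T;L^2(\omega))$.*

**What is new.** The hypotheses of [B2, Theorem 4.3] imply (a). So we lower the dimension bound from $5/3$ to $1$, remove all spatial smoothness beyond $C^1$, and remove the assumption on $\partial_t\nabla\eta$. To my knowledge, (iv) is new even for the fixed domains of [B1] and [Wa].

Case (b) allows non-Lipschitz boundaries. It contains the class $W^{1,\infty}_tL^2\cap W^{1,2}_tW^{1,2}\cap L^2_tW^{3,2}$ of viscoelastic shell displacements, which motivates [B2] but is noted there to be out of reach.

As in [B2], the motion is prescribed and the boundary values are zero. We do not treat the coupled fluid–structure problem. The exponent $\alpha$ is not optimised, and [Wa] obtains larger exponents in its smoother setting.

**Method.** We replace the norm of the pressure by a norm that measures $9/17$ of a time derivative of $u$ in $L^2_tW^{-1,3}_x$. This norm can be estimated using only the scalar Neumann problem at fixed times. Because $9/17>1/2$, it controls the pressure term in (1.2). It also excludes the shear flows that obstruct Liouville theorems in a half-space (see [JSS]).

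Several ideas come from elsewhere. Compactness proofs of partial regularity go back to Lin [Lin], and the reduction to a Liouville theorem follows L. Simon [LS]. Piola transforms are a standard tool for moving domains [LR]. Pressures that are only distributions in time were treated, in a different way, by Wolf [Wo].

Throughout, $C$ denotes absolute constants, and subscripts indicate other dependence. The number $\delta$ is below an absolute constant, which we decrease finitely many times. We fix
$$\gamma=\tfrac9{17},\qquad \beta=\tfrac{21}{20},\qquad r_1=\tfrac1{40},\qquad\text{so that }1<\beta<2\gamma .$$
We use the norm
$$\|v\|_{W^{-1,3}(G)}=\sup\Big\{\int v\cdot\psi:\ \psi\in C_c^\infty(G),\ \|\nabla\psi\|_{3/2}\le1\Big\}.$$
It increases with $G$. By Sobolev's inequality it is at most $C\|v\|_{L^{3/2}(G)}$.

## 2. Estimates at a fixed time

In this section $\Omega$ is a bounded domain satisfying (F1) with $R_0=1$, and $d$ is its signed distance. With $x,r,\nu$ as in (F1),
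$$|d(y)-(y-x)\cdot\nu|\le\delta r\qquad\text{for }y\in B_{r/2}(x). \tag{2.1}$$

A bounded domain $G$ is a *John domain* if each point can be joined to a fixed centre by a curve whose length up to any of its points $y$ is at most a constant times $\operatorname{dist}(y,\partial G)$. We quote two results.

**(B)** ([DRS]; see also [ADM].) On a bounded John domain $G$ there is a linear right inverse $\mathcal B$ of the divergence that maps mean-zero functions in $L^s(G)$ into $W^{1,s}_0(G)$ for all $1<s<\infty$. It satisfies $\|\nabla\mathcal Bg\|_s\le c\|g\|_s$, where $c$ depends only on $s$ and the John constant.

**(N)** ([DK, Theorem 2.4 and Corollary 2.5].) Let $\delta$ be small and let $p\in W^{1,3/2}(\Omega)$ satisfy
$$\int_\Omega\nabla p\cdot\nabla\phi+\lambda p\phi=\int_\Omega g\cdot\nabla\phi+g_0\phi\qquad\text{for all }\phi\in W^{1,3}(\Omega).$$
If $\lambda$ exceeds an absolute constant, then $\|\nabla p\|_{3/2}\le C(\|g\|_{3/2}+\lambda^{-1/2}\|g_0\|_{3/2})$. If $\lambda=0$ and $g_0=0$, then $\|\nabla p\|_{3/2}\le c\|g\|_{3/2}$. By rescaling to unit volume, $c$ depends only on an upper bound for $|\Omega|$.

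**Lemma 3.** *(a) For $0<\ell\le1/2$, the layer $\{|d|<\ell\}$ meets each unit ball in measure at most $C\ell^{3/4}$. If $v\in H^1(\mathbb R^3)$ vanishes outside $\Omega$ and $S$ is measurable, then*
$$\|v\|_{L^2(S\cap\{d<\ell\})}\le C\ell\|\nabla v\|_{L^2((S+B_{4\ell})\cap\{|d|<2\ell\})}.$$

*(b) There is an absolute $K\ge10$ such that for $0<\ell\le1/K$ there is a smooth diffeomorphism $\Theta$ of $\mathbb R^3$, equal to the identity near $\{|d|\ge K\ell\}$, with*
$$|\nabla\Theta-I|\le\tfrac12,\qquad|\Theta(x)-x|\le10\ell,\qquad\Theta(\{d\ge-4\ell\})\subset\{d>4\ell\}.$$

*(c) If $r\le1/10$ and $B_r(x)$ meets $\Omega$, there is a John domain $G$ with absolute John constant such that $\Omega\cap B_r(x)\subset G\subset\Omega\cap B_{10r}(x)$.*

*Proof.* (a) Let $\delta\le1/m$. For $x\in\partial\Omega$ and $r\le1$, the set $\partial\Omega\cap B_r(x)$ is covered by $C_0m^2$ balls of radius $r/m$ centred on $\partial\Omega$. Fix $m\ge2$ with $C_0\le m^{1/4}$ and iterate. The part of $\partial\Omega$ in a ball of radius $2$ is then covered by $C\ell^{-9/4}$ balls of radius $\ell$. This gives the measure bound.

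For the second claim, cover the layer by balls $B_{2\ell}(x_i)$, where $\{x_i\}$ is a maximal $\ell$-separated subset of $\partial\Omega$. They have bounded overlap, and $v$ vanishes on a fixed fraction of each. Apply Poincaré's inequality on those that meet $S$.

(b) Let $s=m\ell$ with a new constant $m\ge20$. Let $\{x_i\}$ be a maximal $s$-separated subset of $\partial\Omega$, and let $\nu_i$ be given by (F1) at $x_i$ and radius $8s$. Choose smooth $\chi_i\ge0$ supported in $B_{3s}(x_i)$ with $\sum\chi_i\le1$, with equality on $\{|d|\le s\}$, and with $\sum|\nabla\chi_i|\le C/s$. Set
$$\Theta(x)=x+10\ell\sum_i\chi_i(x)\nu_i .$$
Fix $m$ so large that $|\nabla\Theta-I|\le1/2$, and put $K=8m$.

If $d(x)>s$, then $d(\Theta(x))>s-10\ell>4\ell$. Suppose $-4\ell\le d(x)\le s$. For each $i$ with $\chi_i(x)\ne0$, (2.1) gives
$$|d(y)-d(x)-(y-x)\cdot\nu_i|\le16\delta s\qquad\text{for }|y-x|\le s.$$
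So these $\nu_i$ differ by at most $32\delta$. For small $\delta$,
$$d(\Theta(x))\ge d(x)+10\ell(1-32\delta)-16\delta m\ell>4\ell .$$

(c) If $B_r(x)\subset\Omega$, take $G=B_r(x)$. Otherwise choose $x_0\in\partial\Omega\cap B_r(x)$. Put $y_*=x_0+3r\nu$, with $\nu$ given by (F1) at $x_0$ and radius $10r$.

Start from $y\in\Omega\cap B_r(x)$. If $d(y)<r$, apply (2.1) at a nearest boundary point with radius $6d(y)$, and move a distance $d(y)$ in the corresponding direction. This multiplies $d$ by at least $3/2$, and $d\ge d(y)/2$ on the way. Repeat until $d\ge r$. The total length is at most $3r$. Then go straight to $y_*$. By (2.1), $d\ge r/2$ on this last segment.

These paths stay in $B_{5r}(x_0)$, and the length up to a point $y'$ is at most $Cd(y')$. Let $G$ be the union of the balls $B_{d(y')/2}(y')$ over all points $y'$ of all the paths. From a point of such a ball, go straight to $y'$ and follow the path. At any later point $y''$ we have $d(y')\le d(y'')+|y'-y''|\le Cd(y'')$. So the length travelled is at most $Cd(y'')\le 2C\operatorname{dist}(y'',\partial G)$. ∎

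The map $\Theta$ sends the layer $\{|d|<K\ell\}$ onto itself. Its Piola transform
$$\Theta_*v=\big((\det\nabla\Theta)^{-1}\nabla\Theta\,v\big)\circ\Theta^{-1}$$
preserves solenoidal fields.

**Lemma 4.** *Write $\Omega^r=\Omega\cap B_r$. Let $V\in C_c^\infty(\Omega)$ be solenoidal and let $p\in H^1(\Omega^{1/2})$. Put $g=V+\nabla p$ and $\Gamma=\|g\|_{L^{3/2}(\Omega^{1/2})}$. Then*
$$\|V\|_{L^{3/2}(B_{r_1})}\le C\Gamma+C\min\big\{\|V\|_{W^{-1,3}(B_{1/2})},\ \|p\|_{L^{3/2}(\Omega^{1/2})}\big\}. \tag{2.2}$$
*For each $0<\theta\le r_1/8$ there is $\delta(\theta)>0$ such that, if $\delta\le\delta(\theta)$,*
$$\|V\|_{L^{3/2}(B_\theta)}\le C\theta^2\|V\|_{W^{-1,3}(B_{1/2})}+C_\theta\Gamma. \tag{2.3}$$

*Proof.* Let $r\le s<s'\le2r\le1/2$, and let $\chi$ be a cutoff between $B_s$ and $B_{s'}$. Since $\int V\cdot\nabla(\chi\phi)=0$, the function $\chi p$ satisfies the identity in (N) with data
$$\chi g+p\nabla\chi\qquad\text{and}\qquad(g-\nabla p)\cdot\nabla\chi+\lambda\chi p.$$
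Take $\lambda$ to be a large multiple of $(s'-s)^{-2}$. Then
$$\|\nabla p\|_{L^{3/2}(\Omega^s)}\le\tfrac12\|\nabla p\|_{L^{3/2}(\Omega^{s'})}+C(s'-s)^{-1}\|p\|_{L^{3/2}(\Omega^{2r})}+C\Gamma .$$
We may subtract a constant from $p$, so the standard iteration over radii gives
$$\|\nabla p\|_{L^{3/2}(\Omega^r)}\le Cr^{-1}\inf_c\|p-c\|_{L^{3/2}(\Omega^{2r})}+C\Gamma. \tag{2.4}$$
By Lemma 3(c), (B) and duality,
$$\inf_c\|p-c\|_{L^3(\Omega^{2r_1})}\le C\|\nabla p\|_{W^{-1,3}(\Omega^{1/2})}\le C\|V\|_{W^{-1,3}(B_{1/2})}+C\Gamma. \tag{2.5}$$
These two estimates prove (2.2).

We claim that there is an absolute $C_0$ with the following property. For each $\theta$ there is $\delta(\theta)$ such that, if
$$\|p\|_{L^3(\Omega^{r_1})}+\|\nabla p\|_{L^{3/2}(\Omega^{r_1})}\le1\quad\text{and}\quad\delta,\Gamma\le\delta(\theta),$$
then $\inf_c\|p-c\|_{L^{3/2}(\Omega^{2\theta})}\le C_0\theta^3$.

Otherwise take counterexamples $(\Omega_k,p_k)$ with $\delta_k,\Gamma_k\to0$. Along a subsequence, $\Omega_k\cap B_{r_1}$ converges to $H\cap B_{r_1}$, where $H$ is a half-space, $\mathbb R^3$, or empty. Rellich's theorem on compact subsets of $H\cap B_{r_1}$ and the $L^3$ bound give $1_{\Omega_k}p_k\to1_Hp$ in $L^{3/2}(B_{r_1})$. Also $1_{\Omega_k}\nabla p_k\rightharpoonup1_H\nabla p$.

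Hence $\int_H\nabla p\cdot\nabla\phi=0$ for all $\phi\in C_c^\infty(B_{r_1})$. By even reflection and interior estimates for harmonic functions, $|\nabla p|\le C$ on $H\cap B_{r_1/4}$. So $\inf_c\|p-c\|_{L^{3/2}(H\cap B_{2\theta})}\le C\theta^3$. This is a contradiction if $C_0>C$.

To prove (2.3), subtract the constant in (2.5) from $p$ and divide by $C(\|V\|_{W^{-1,3}(B_{1/2})}+\Gamma)+\Gamma/\delta(\theta)$. By (2.4) and (2.5), the claim applies. Now use (2.4) with $r=\theta$. ∎

## 3. More than half a time derivative

Let $\tau_hu(t)=u(t+h)-u(t)$ and $I_r^h=\{t\in I_r:t+h\in I_r\}$. On an admissible cylinder $Q_r$ define
$$A(r)=r^{-1/2}\|u\|_{L^\infty L^2(Q_r)},\qquad E(r)=r^{-1/2}\|\nabla u\|_{L^2(Q_r)},$$
$$Z(r)=r^{-3/2}\|u-(u)_{Q_r}\|_{L^2(Q_r)},\qquad N(r)=E(r)+r^{-1}\|b\|_{L^2L^1(Q_r)},$$
where $(u)_{Q_r}$ is the mean. Our substitute for the norm of the pressure is
$$P(r)=r^{2\gamma-2}\sup_{0<h<2r^2}h^{-\gamma}\|\tau_hu\|_{L^2(I_r^h;W^{-1,3}(B_r))}.$$
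These quantities are invariant under $u\mapsto ru(rx,r^2t)$, $b\mapsto r^3b(rx,r^2t)$. This scaling preserves $\delta$ and replaces $R_0$ by $R_0/r$. We therefore state local results for an admissible $Q_1$, translated to the origin.

Fix $\psi\in C_c^\infty(B_1)$ with integral one, and put $m(t)=\int u\psi\,dx$. Then $\|u-m\|_{L^2(Q_1)}\le CE(1)$ and $\|\tau_hm\|_{L^2(I_1^h)}\le CP(1)$. Integrating the square of the second bound in $h$ controls the oscillation of $m$. Hence
$$Z\le C(E+P). \tag{3.1}$$

**Proposition 5.** *Let $u$ be a Stokes solution with force $b$.*

*(a) For $0<h<T$, with time norms over $(0,T-h)$,*
$$h^{-\gamma}\|\tau_hu\|_{L^2W^{-1,3}(\mathbb R^3)}+h^{-1/2}\|\tau_hu\|_{L^2L^{3/2}}\le C_D\big(\|\nabla u\|_2+\|b\|_{L^2L^1}\big).$$
*In particular, $P$ is always finite.*

*There is an absolute $\theta_0\in(0,r_1/8]$ such that the following hold if $Q_1$ is admissible.*

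*(b) $\|\tau_hu\|_{L^2(I_1^h;L^{3/2}(B_{r_1}))}\le Ch^{1/2}(P(1)+N(1))$.*

*(c) If $\theta\le\theta_0$ and $\delta\le\delta(\theta)$, then $P(\theta)\le C\theta^{2\gamma}P(1)+C_\theta N(1)$.*

*(d) If $\pi$ is a pressure function in $Q_1$, then $P(\theta_0)\le C\big(N(1)+\|\pi\|_{L^{3/2}(D\cap Q_1)}\big)$.*

*Proof.* Let $\rho_\ell$ be an even spatial mollifier supported in $B_\ell$. Let $\ell$ be below a small absolute constant, and let $0<h\le\ell^2$. Fix Lebesgue points $t,t+h\in I_1$ of the $L^2$-valued function $u$. Write $\Omega=\Omega_t$ and $d=d(\cdot,t)$, and set
$$v=\rho_\ell*\tau_hu(t),\qquad w=\int_t^{t+h}\rho_\ell*(\Delta u+b)\,ds .$$
By (F2), $v$ is supported in $\{d\ge-2\ell\}$. If $\psi\in C_c^\infty(\{d>3\ell\})$ is solenoidal, then $\rho_\ell*\psi$ is supported in $\Omega_s$ for all $s$ near $[t,t+h]$. Testing the equation gives $\int(w-v)\cdot\psi=0$. By de Rham's theorem, $w-v=\nabla p_0$ in $\{d>3\ell\}$ for a smooth $p_0$.

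With $\Theta$ from Lemma 3(b), put
$$V=\Theta_*v,\qquad p=p_0\circ\Theta,\qquad g=V+\nabla p .$$
Then $V\in C_c^\infty(\Omega)$ is solenoidal, and $p$ is smooth near $\overline\Omega$. Let $S=\{|d|<K\ell\}$. We have $V=v$ outside $S$ and $g=w$ in $\Omega\setminus S$. Since $\Theta(S)=S$,
$$\|g\|_{L^{3/2}(\Omega\cap B_{1/2})}+\|V-v\|_{L^{3/2}(B_{1/2})}\le C\|w\|_{L^{3/2}(B_{3/4})}+C\|v\|_{L^{3/2}(S\cap B_{3/4})}.$$

Define
$$e_1(t)=\|\nabla u(t)\|_{L^2(B_1)}+\|\nabla u(t+h)\|_{L^2(B_1)},\qquad e_2(t)=\int_t^{t+h}\big(\|\nabla u\|_{L^2(B_1)}+\|b\|_{L^1(B_1)}\big)ds.$$
Since $\|\nabla\rho_\ell\|_1+\|\rho_\ell\|_{3/2}\le C/\ell$, the term with $w$ is at most $Ce_2/\ell$. By Hölder's inequality and Lemma 3(a), applied at times $t$ and $t+h$, the term with $v$ is at most $C(\ell^{3/4})^{1/6}\ell\,e_1=C\ell^{9/8}e_1$.

Next we estimate the mollification error. Write $a=\tau_hu(t)$ and let $\psi\in C_c^\infty(B_{1/2})$. Since $\rho_\ell$ is even,
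$$\int(a-v)\cdot\psi=\frac12\iint\rho_\ell(y)\,\big(a(x)-a(x-y)\big)\cdot\big(\psi(x)-\psi(x-y)\big)\,dx\,dy .$$
Interpolation between $L^{3/2}$ and $L^3$ gives $\|\psi-\psi(\cdot-y)\|_2\le C|y|^{1/2}\|\nabla\psi\|_{3/2}$. Hence $\|a-v\|_{W^{-1,3}(B_{1/2})}\le C\ell^{3/2}e_1$.

Altogether, with $e=\ell^{9/8}e_1+e_2/\ell$,
$$\|g\|_{L^{3/2}(\Omega\cap B_{1/2})}+\|V-v\|_{L^{3/2}(B_{1/2})}+\|V-\tau_hu(t)\|_{W^{-1,3}(B_{1/2})}\le Ce(t), \tag{3.2}$$
$$\|e\|_{L^2(I_1^h)}\le C(\ell^{9/8}+h/\ell)N(1). \tag{3.3}$$

*Proof of (c).* Choose $\ell=h^{8/17}$, so that $\ell^{9/8}=h/\ell=h^\gamma$. This is allowed for all $h<2\theta_0^2$ if $\theta_0$ is small. By (2.3) and (3.2),
$$\|\tau_hu(t)\|_{W^{-1,3}(B_\theta)}\le C\theta^2\|\tau_hu(t)\|_{W^{-1,3}(B_1)}+C_\theta e(t).$$
Take the $L^2$ norm in $t$ and multiply by $\theta^{2\gamma-2}h^{-\gamma}$.

*Proof of (d).* Use the same $\ell$. In $B_{3/4}\cap\{d>3\ell\}$ we may take $p_0=\int_t^{t+h}\rho_\ell*\pi\,ds$. By Young's inequality in time, $\|p\|_{L^{3/2}(\Omega\cap B_{1/2})}$ has $L^2_t$ norm at most $Ch^{5/6}\|\pi\|_{3/2}$. Since $5/6>\gamma$, the claim follows from (2.2), (3.2) and (3.3).

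*Proof of (b).* For small $h$ choose $\ell=h^{1/2}$. Use (2.2), (3.2), (3.3) and $\|v-\tau_hu(t)\|_{L^{3/2}(B_{1/2})}\le C\ell e_1$. A larger increment is a sum of boundedly many small ones.

*Proof of (a).* Scale so that $R_0=1$, and repeat the argument with every ball replaced by $\mathbb R^3$. Now $|S|\le C_D\ell^{3/4}$. In place of Lemma 4 use the case $\lambda=0$ of (N), which gives $\|V\|_{3/2}\le C_D\|g\|_{L^{3/2}(\Omega)}$. The choices $\ell=h^{8/17}$ and $\ell=h^{1/2}$ give the two bounds for small $h$. Larger $h$ follow by subdivision. ∎

## 4. The pressure term

For a compactly supported function or vector field $g$ on $\mathbb R^4$, put
$$\|g\|_*=\|g\|_2+\|\nabla g\|_2+\sup_{h>0}h^{-1/2}\|\tau_hg\|_{L^2L^{3/2}}.$$
For a small cylinder $Q$, let $\mathcal G(Q)$ consist of the scalar functions $g$ with compact support in $Q$ such that
$$\|g\|_*<\infty,\qquad g=0\text{ a.e. outside }D,\qquad\int g(x,t)\,dx=0\text{ for a.e. }t .$$
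Let $\mathcal G_0(Q)=\mathcal G(Q)\cap C_c^\infty(D)$. By Proposition 5(a), $u\cdot\nabla\zeta\in\mathcal G(Q)$ for every Stokes solution $u$ and every $\zeta\in C_c^\infty(Q)$.

**An approximation operator.** Let $g$ vanish outside $D$, have compact support in time, and satisfy $\|g\|_*<\infty$. Divide the time axis into intervals of length $\ell^2$. On each, let $\Theta$ be the map of Lemma 3(b) for the domain at the left endpoint. Set
$$g^\ell(t)=(g(t)/\det\nabla\Theta)\circ\Theta^{-1}\ \text{ for scalars},\qquad g^\ell(t)=\Theta_*g(t)\ \text{ for vector fields}.$$
Let $\sigma_\ell$ be the product of $\rho_\ell$ and an even time mollifier at scale $\ell^2$. Define $S_\ell g=\sigma_\ell*g^\ell$.

For small $\ell$, $S_\ell g$ is smooth and, by (F2), supported in $D\cap\{d\ge2\ell\}$. The operator $S_\ell$ preserves zero spatial means of scalars and solenoidality of vector fields.

The remainder $R_\ell=S_\ell g-\sigma_\ell*g$ is supported in $\{|d|<2K\ell\}$. By Lemma 3(a),
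$$\|R_\ell\|_2+\ell\|\nabla R_\ell\|_2+\ell^2\|\partial_tR_\ell\|_2\le C\|g\|_{L^2(\{d<2K\ell\})}\le C\ell\|\nabla g\|_{L^2(\{|d|<4K\ell\})}. \tag{4.1}$$
In particular, $\|\tau_hR_\ell\|_2\le C\min\{\ell,h/\ell\}\|\nabla g\|_2\le Ch^{1/2}\|\nabla g\|_2$. Combining this with the usual estimates for $\sigma_\ell*g$, we get
$$\|S_\ell g\|_*\le C\|g\|_*,\qquad\|S_\ell g-g\|_{L^2L^{3/2}}+\ell^2\|\partial_tS_\ell g\|_{L^2L^{3/2}}\le C\min\{\ell\|g\|_*,\|g\|_2\}. \tag{4.2}$$
Here $C$ is absolute if $g$ is supported in $Q_1$, and otherwise depends on the size of the support.

The measure of the layers tends to zero. Hence $S_\ell g\to g$ in $L^2H^1$, and also in $L^3$ if $g\in L^3$.

**Proposition 6.** *Let $u$ be a Stokes solution, let $Q_1$ be admissible, and let $Q=Q_{r_1}$. Each $g\in\mathcal G_0(Q)$ is the divergence of a test field supported in $Q_1$. The functional $\Pi$ has a unique linear extension from $\mathcal G_0(Q)$ to $\mathcal G(Q)$ satisfying*
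$$|\Pi(g)|\le C\big(P(1)+N(1)\big)\|g\|_*^{19/20}\|g\|_2^{1/20}. \tag{4.3}$$
*If $\pi$ is a pressure function in $Q_1$ and $g\in\mathcal G(Q)\cap L^3$, then $\Pi(g)=\iint\pi g$.*

By (4.3), $\Pi(g)=\lim\Pi(g_k)$ for every sequence in $\mathcal G_0(Q)$ that is bounded in $\|\cdot\|_*$ and converges to $g$ in $L^2$. So $\Pi(g)$ depends neither on the choices made in $S_\ell$ nor on the small cylinder containing the support of $g$. This completes the definition (1.2).

*Proof. Step 1: one scale.* Let $\ell$ be small. Let $g$ be smooth, with zero spatial means, and compactly supported in $Q_{2r_1}\cap\{d\ge2\ell\}$. We show
$$|\Pi(g)|\le CP(1)\,\ell^{2\gamma-2}\big(\|g\|_{L^2L^{3/2}}+\ell^2\|\partial_tg\|_{L^2L^{3/2}}\big)+CN(1)\|g\|_{L^2L^4}. \tag{4.4}$$

Take a partition of unity $\chi_i(t)$ subordinate to intervals $J_i$ of length $(\ell/K)^2$, with bounded overlap and $|\chi_i'|\le C\ell^{-2}$. Keep only those $i$ with $\chi_ig\ne0$, and fix $t_i\in J_i$.

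Let $G_i$ be the John domain of Lemma 3(c) for $\Omega_{t_i}\cap B_{2r_1}$. Let $\Theta_i$ be the map of Lemma 3(b) for $\Omega_{t_i}$ with parameter $\ell/K$. Then $U_i=\Theta_i(G_i)$ is a John domain with absolute constant, and $U_i\times J_i\Subset D\cap Q_1$ by (F2). For $t\in J_i$, the map $\Theta_i$ fixes the support of $g(t)$, so this support lies in $U_i$.

Let $\psi_i=\mathcal B_{U_i}(\chi_ig)$. Then $\sum\psi_i$ is a test field with divergence $g$. By (B) and Morrey's inequality,
$$\|\psi_i(t)\|_\infty+\|\nabla\psi_i(t)\|_2\le C\|g(t)\|_4 .$$
This bounds the terms of $\Lambda(\sum\psi_i)$ that contain $\nabla u$ and $b$.

Let $\bar u_i$ be the time average of $u$ over $J_i$. Since $\int\partial_t\psi_i\,dt=0$,
$$\Big|\iint u\cdot\partial_t\psi_i\Big|\le C\int_{J_i}\|u-\bar u_i\|_{W^{-1,3}(B_1)}\|\partial_t(\chi_ig)\|_{3/2}\,dt .$$
Moreover,
$$\sum_i\int_{J_i}\|u-\bar u_i\|^2_{W^{-1,3}(B_1)}dt\le C\ell^{-2}\int_0^{\ell^2}\|\tau_hu\|^2_{L^2(I_1^h;W^{-1,3}(B_1))}dh\le C\ell^{4\gamma}P(1)^2 .$$
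The Cauchy–Schwarz inequality gives (4.4).

*Step 2: summation.* Let $g\in\mathcal G_0(Q)$. Put $\ell_k=2^{-k}\ell_0$, where $\ell_0$ is a small absolute constant. Set
$$g_0=S_{\ell_0}g,\qquad g_k=S_{\ell_k}g-S_{\ell_{k-1}}g,\qquad m_k=\min\{\ell_k\|g\|_*,\|g\|_2\}.$$
For small $\ell$ we have $S_\ell g=\sigma_\ell*g$, which converges to $g$ in $C_c^\infty(D)$. By (4.4) at a fixed scale, $\Pi(g)=\sum\Pi(g_k)$.

By (4.2) and Sobolev's inequality,
$$\|g_k\|_{L^2L^{3/2}}+\ell_k^2\|\partial_tg_k\|_{L^2L^{3/2}}\le Cm_k,\qquad\|g_k\|_{L^2L^6}\le C\|g\|_* .$$
Hence $\|g_k\|_{L^2L^4}\le C\|g\|_*^{5/6}m_k^{1/6}$. Applying (4.4) at scale $\ell_k$ gives
$$|\Pi(g_k)|\le C\big(P(1)+N(1)\big)\Big(\ell_k^{\frac1{17}-\frac1{20}}+\ell_k^{\frac16-\frac1{20}}\Big)\|g\|_*^{19/20}\|g\|_2^{1/20}.$$
Summing proves (4.3) on $\mathcal G_0(Q)$.

For $g\in\mathcal G(Q)$ we have $S_\ell g\in\mathcal G_0(Q)$ when $\ell$ is small. By (4.2) and (4.3), $\Pi(S_\ell g)$ converges, and the limit is the unique extension. The last assertion follows from $S_\ell g\to g$ in $L^3$. ∎

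For weak solutions of (1.1), set
$$F(r)=r^{3-5/q}\|f\|_{L^q(Q_r)},\qquad M=P+E+AE+F .$$
Hölder's inequality gives
$$r^{-1}\|b\|_{L^2L^1(Q_r)}\le A(r)E(r)+CF(r). \tag{4.5}$$
Together with (3.1), this shows $N+Z\le CM$.

**Proposition 7.** *Let $u$ be suitable, let $Q_1$ be admissible, and let $\theta\le\theta_0$. Then*
$$E(\theta)\le C_\theta M(1)^{39/40}Z(1)^{1/40},\qquad A(\theta)\le C\theta A(1)+C_\theta M(1).$$

*Proof.* Quantities without an argument are evaluated at $1$. If $Q_{r_1}\subset D$, let $c=(u)_{Q_1}$. Otherwise let $c=0$; in this case (F1) and (F2) show that $u$ vanishes on a fixed fraction of $Q_1$. In both cases $v=u-c$ satisfies
$$\|v\|_{L^2(Q_1)}\le CZ,\qquad |c|+\|v\|_{L^\infty L^2(Q_1)}\le CA .$$

Let $\zeta\in C_c^\infty(Q_{r_1})$ be nonnegative, and write $\mathcal L\zeta=\partial_t\zeta+\Delta\zeta+u\cdot\nabla\zeta$. We have $\iint\mathcal L\zeta=0$ and
$$\Pi(c\cdot\nabla\zeta)=\Lambda(\zeta c)=-\iint\big((u\cdot c)\mathcal L\zeta+\zeta f\cdot c\big).$$
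So (1.2) becomes
$$\iint\zeta|\nabla u|^2\le\iint\big(\tfrac12|v|^2\mathcal L\zeta+\zeta f\cdot v\big)+\Pi(v\cdot\nabla\zeta). \tag{4.6}$$

Take $\zeta=\chi(t)\zeta_0$. Here $\zeta_0$ is a fixed cutoff equal to one on $Q_{r_1/2}$, and $\chi$ is smooth and nonincreasing with values in $[0,1]$.

Let $m(t)$ be the mean of $v(t)$ over $B_1$. Since $u$ is solenoidal,
$$\Big|\iint|v|^2u\cdot\nabla\zeta\Big|=\Big|\iint(v-m)\cdot(v+m)\,u\cdot\nabla\zeta\Big|\le CAE\|v\|_{L^2L^3(Q_1)}\le CM^{3/2}Z^{1/2}.$$
By Proposition 5(b), $\|v\cdot\nabla\zeta_0\|_*\le CM$. Since $\|\tau_h\chi\|_{L^2(\mathbb R)}\le h^{1/2}$, we also have $\|v\cdot\nabla\zeta\|_*\le C(M+A)$.

First take $\chi=1$. By (4.6) and (4.3),
$$\iint_{Q_{r_1/2}}|\nabla u|^2\le C\big(Z^2+FZ+M^{3/2}Z^{1/2}+M^{39/20}Z^{1/20}\big)\le CM^{39/20}Z^{1/20}.$$
This is the first estimate.

Next let $\chi$ approach the indicator function of $(-\infty,t)$. For a.e. $t\in I_{r_1/2}$ we obtain $\|v(t)\|^2_{L^2(B_{r_1/2})}\le CM(M+A)$. Therefore
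$$A(\theta)\le C\theta|c|+C\theta^{-1/2}\big(M(M+A)\big)^{1/2}\le C\theta A+C_\theta M. \qquad∎$$

## 5. A Liouville theorem and a compactness lemma

**Lemma 8.** *Let $H$ be $\mathbb R^3$ or an open half-space. Let $v$ be solenoidal, with $v,\nabla v\in L^2_{\rm loc}(\mathbb R^4)$ and $v=0$ outside $H\times\mathbb R$. Suppose that $v$ solves the Stokes system without force in $H\times\mathbb R$, tested against solenoidal fields. If $E(R)+P(R)=O(R^\beta)$ as $R\to\infty$, then $v$ is constant.*

*Proof.* The growth condition does not depend on the centre. It implies that the mean of $|\nabla v|^2$ over $Q_R$ is $O(R^{2\beta-4})$, which tends to zero.

Let $\psi\in C_c^\infty(B_1)$ have integral one. Put $\psi_R=R^{-3}\psi(\cdot/R)$ and $m_R(t)=\int v\psi_R\,dx$. Since $\|\nabla\psi_R\|_{3/2}=O(R^{-2})$, for every bounded interval $I$ we have
$$\|\tau_hm_R\|_{L^2(I)}=O(h^\gamma R^{\beta-2\gamma})\to0, \tag{5.1}$$
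uniformly for bounded $h$. Hence $m_R'\to0$ in distributions. Note also that $\operatorname{curl}v$ solves the heat equation in $H\times\mathbb R$.

*The case $H=\mathbb R^3$.* Interior estimates for the heat equation give $\operatorname{curl}v=0$, so $v(t)$ is harmonic. For radial $\psi$ we have $m_R(t)=v(0,t)$. By (5.1), applied at every centre, $v$ is independent of time. Then $\nabla v$ is harmonic with mean square tending to zero, so $\nabla v=0$.

*The case $H=\{x_3>0\}$.* By Poincaré's inequality, $v$ has polynomial growth in $L^2$. Let $\mathcal F$ be the Fourier transform in $(x_1,x_2,t)$, with dual variables $(\xi,\xi_0)$. Fix $\chi(\xi,\xi_0)\in C_c^\infty(\{\xi\ne0\})$ and write $\hat v=\chi\mathcal Fv$. Put
$$k=|\xi|,\qquad\mu=(k^2+i\xi_0)^{1/2},\quad\operatorname{Re}\mu>0,$$
$$Y_1=(\partial_3+\mu)(\xi_1\hat v_2-\xi_2\hat v_1),\qquad Y_2=(\partial_3+k)(\partial_3+\mu)\hat v_3 .$$
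Both $(\operatorname{curl}v)_3$ and $\Delta v_3$ solve the heat equation for $x_3>0$. Hence
$$(\partial_3-\mu)Y_1=0,\qquad(\partial_3-k)(\partial_3-\mu)Y_2=0\qquad\text{for }x_3>0 .$$

Let $a\in\{k,\mu\}$, and let $Y$ be a tempered distribution with frequencies in $\operatorname{supp}\chi$. If $(\partial_3-a)Y=0$ for $x_3>0$, then $Y=0$ there. Indeed, any test function $\phi$ supported in $\{x_3>0,\ \xi\ne0\}$ equals $(\partial_3+a)\Phi$, where
$$\Phi=\int_0^{x_3}e^{-a(x_3-s)}\phi(\xi,\xi_0,s)\,ds$$
is a Schwartz function supported in $\{x_3>0\}$.

Thus $Y_1=Y_2=0$ for $x_3\ne0$. Because $\partial_3\hat v_3=-i(\xi_1\hat v_1+\xi_2\hat v_2)$, each $Y_j$ is a combination of $\hat v$ and $\partial_3\hat v$ with smooth coefficients. So it is the transform of a locally square integrable function, and has no part concentrated on $\{x_3=0\}$. Hence $Y_1=Y_2=0$ everywhere.

These are ordinary differential equations in $x_3$, and $\hat v=0$ for $x_3<0$. So $\hat v_3=0$ and $\xi_1\hat v_2=\xi_2\hat v_1$. With the divergence condition, this gives $\hat v=0$.

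Therefore $\mathcal Fv$ is supported in $\{\xi=0\}$, and $v$ is a polynomial in $(x_1,x_2)$. If $\partial_3v$ depended on $(x_1,x_2)$, then $\iint_{Q_R}|\nabla v|^2$ would grow at least like $R^4$. This is impossible, since $1+2\beta<4$. Hence $v=v(x_3,t)$ and $v_3=0$.

The vorticity equation now gives $\partial_tv-\partial_3^2v=c(t)$ for $x_3>0$, where $c$ is a distribution in time. Choose $\psi$ supported in $H$. Then
$$c=m_R'+\int\partial_3v\,\partial_3\psi_R\,dx .$$
The last term is $O(R^{\beta-2})$ in $L^2(I)$, so $c=0$. The odd extension of $v|_{x_3>0}$ therefore solves the heat equation on $\mathbb R^2$. Its $x_3$-derivative has mean square tending to zero, so it vanishes. Thus $v=0$. ∎

**Lemma 9.** *Given $0<\theta<1/2$ and $\kappa>0$, there are $J\in\mathbb N$ and $\varepsilon>0$ with the following property. Let $\delta\le\varepsilon$, let $u$ be a Stokes solution, and let $Q_{\theta^{-J}r}$ be admissible. Suppose that for some $\lambda>0$*
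$$(E+P)(\theta^{-i}r)\le\theta^{-i\beta}\lambda\quad(0\le i\le J),\qquad r^{-1}\|b\|_{L^2L^1(Q_{\theta^{-J}r})}\le\varepsilon\lambda .$$
*Then $Z(r)\le\kappa\lambda$.*

*Proof.* By scaling and linearity, take $r=\lambda=1$. Suppose there are counterexamples $(u_k,D_k)$ with $J=k$, $\varepsilon=1/k$ and $Z(1)>\kappa$. Since $D_k$ meets $Q_1$, the numbers $d_k(0,0)$ are bounded below. After passing to a subsequence, one of two cases occurs.

* $d_k(0,0)\to\infty$. Put $H=\mathbb R^3$ and $v_k=u_k-(u_k)_{Q_1}$.
* $d_k(0,0)$ stays bounded. Apply (2.1) with radius $\sqrt k$ at a boundary point nearest to the origin, and use (F2). A subsequence of $d_k$ converges locally uniformly on $\mathbb R^4$ to the signed distance of a fixed half-space $H$. Put $v_k=u_k$.

By (3.1), $v_k$ is bounded in $L^2H^1(Q_R)$ for every $R$. In the second case we use here that $v_k$ vanishes on a fixed cylinder. The bounds on $P$ make the time translations equicontinuous in $L^2W^{-1,3}$. By the Aubin–Lions–Simon theorem [JS], a subsequence converges in $L^2_{\rm loc}(\mathbb R^4)$.

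The limit satisfies the hypotheses of Lemma 8, so it is constant. This contradicts $Z(1)>\kappa$. ∎

## 6. Partial regularity

Let $u$ be suitable. Since $\beta<2\gamma$, Propositions 5(c) and 7 allow us to fix absolute constants $\theta\le\theta_0$ and $C_1\ge1$ with the following property. For $\delta\le\delta(\theta)$ and every admissible $Q_r$,
$$\begin{aligned}P(\theta r)&\le\tfrac14\theta^\beta P+C_1(E+AE+F),\\ A(\theta r)&\le\tfrac14A+C_1M,\\ E(\theta r)&\le C_1M^{39/40}Z^{1/40}.\end{aligned} \tag{6.1}$$
The right-hand sides are evaluated at $r$.

Put $X=P+8C_1\theta^{-\beta}E$. If $A(r)\le1$, then $M\le X+F$. Young's inequality then gives an absolute $C_2$ with
$$X(\theta r)\le\tfrac12\theta^\beta X+C_2(Z+F),\qquad A(\theta r)\le\tfrac14A+C_1(X+F). \tag{6.2}$$
Let $J$ and $\varepsilon$ be given by Lemma 9 for $\kappa=\theta^\beta/(4C_2)$. We now fix $\delta_0\le\min\{\varepsilon,\delta(\theta)\}$, small enough for Sections 2–4.

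**Proposition 10.** *There is an absolute $\varepsilon_1>0$ such that, if $Q_r(z_0)$ is admissible and $(A+E+P+F)(r)\le\varepsilon_1$, then $u\in C^{\alpha,\alpha/2}(Q_{r/4}(z_0))$.*

*Proof.* Take $r=1$. Fix $z\in Q_{1/2}(z_0)$ and centre all quantities at $z$. Let $\mu\le1$ be a small absolute constant, and put
$$s_j=\theta^j/2,\qquad\lambda_j=\mu\,\theta^{(1+\alpha)j}.$$
If $\varepsilon_1\le\mu^2$, then $F(s_j)\le\mu\lambda_j$, because $3-5/q\ge1+\alpha$. We prove by induction that
$$X(s_j)\le\lambda_j,\qquad A(s_j)\le4C_1\mu\le1. \tag{6.3}$$
For $j\le J$ this follows from $Q_{s_j}(z)\subset Q_1(z_0)$, if $\varepsilon_1$ is small in terms of $\mu$, $\theta$ and $J$.

Suppose (6.3) holds up to some $j\ge J$. Since $1+\alpha\le\beta$,
$$(E+P)(\theta^{-i}s_j)\le\lambda_{j-i}\le\theta^{-i\beta}\lambda_j\qquad(0\le i\le J).$$
By (4.5), for small $\mu$,
$$s_j^{-1}\|b\|_{L^2L^1(Q_{s_{j-J}})}\le C\theta^{-J}\mu\lambda_{j-J}\le C\theta^{-J(1+\beta)}\mu\lambda_j\le\varepsilon\lambda_j .$$
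Lemma 9 gives $Z(s_j)\le\kappa\lambda_j$. If $C_2\mu\le\theta^\beta/4$, then (6.2) yields
$$X(s_{j+1})\le\theta^\beta\lambda_j\le\lambda_{j+1},\qquad A(s_{j+1})\le3C_1\mu .$$
This proves (6.3).

By (3.1), the mean of $|u-(u)_{Q_s(z)}|^2$ over $Q_s(z)$ is at most $Cs^{2\alpha}$ for all $s\le1/2$ and all $z\in Q_{1/2}(z_0)$. Campanato's characterisation of Hölder spaces completes the proof. ∎

**Proof of Theorem 1(ii).** Take $r=1$. By Proposition 6, the pressure term in (1.2) is $\iint\pi\,u\cdot\nabla\zeta$. With the test functions $\chi\zeta_0$ from Proposition 7, Hölder's inequality gives $(A+E)(r_1/2)\le C\varepsilon_0^{1/3}$.

By (4.5) and Proposition 5(d), applied on $Q_{r_1/2}$, we get $P(\theta_0r_1/2)\le C\varepsilon_0^{1/3}$. For small $\varepsilon_0$, Proposition 10 applies at radius $\theta_0r_1/2$. ∎

**Proof of Theorem 1(iii).** For all small $r$ we have $E(r)+F(r)\le2\varepsilon_0^{1/2}$. Put $Y=A+4C_1P$, which is finite by Proposition 5(a). If $\varepsilon_0$ is small, (6.1) gives
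$$Y(\theta r)\le\big(\tfrac14+CE\big)A+2C_1P+C(E+F)\le\tfrac12Y(r)+C\varepsilon_0^{1/2}.$$
Hence $\limsup_jY(\theta^jr)\le C\varepsilon_0^{1/2}$. Proposition 10 applies at radius $\theta^jr$ for large $j$. ∎

**Proof of Theorem 1(iv).** The set of regular points is open by definition. The rest is the covering argument of [CKN].

Let $U\supset\Sigma$ be open and let $s>0$. By (iii) and Vitali's lemma, there are disjoint cylinders $Q_{s_i}(z_i)\subset U$ with $s_i<s$ such that the cylinders $Q_{5s_i}(z_i)$ cover $\Sigma$ and
$$\sum_is_i\le\frac2{\varepsilon_0}\iint_U|\nabla u|^2 .$$
Letting $s\to0$ gives $\mathcal P^1(\Sigma)\le C\iint_U|\nabla u|^2$. In particular, $\Sigma$ has Lebesgue measure zero. So $U$ can be chosen with arbitrarily small measure, and $\mathcal P^1(\Sigma)=0$. ∎

## 7. Existence

**Lemma 11.** *Let $u$ be a Stokes solution whose force $b$ also belongs to $L^2(D)$. For smooth $\zeta$ compactly supported in a small cylinder,*
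$$\iint\zeta|\nabla u|^2=\iint\Big(\tfrac12|u|^2(\partial_t\zeta+\Delta\zeta)+\zeta b\cdot u\Big)+\Pi(u\cdot\nabla\zeta).$$

*Proof.* We apply $S_\ell$ to $u$ after multiplying by a time cutoff equal to one near $\operatorname{supp}\zeta$. The field $S_\ell u$ is solenoidal. By Propositions 5(a) and 6 and by (4.2),
$$\Lambda(\zeta S_\ell u)=\Pi(S_\ell u\cdot\nabla\zeta)\to\Pi(u\cdot\nabla\zeta).$$
Since $S_\ell u\to u$ in $L^2H^1$, it suffices to prove
$$\iint\zeta u\cdot\partial_tS_\ell u\to-\frac12\iint|u|^2\partial_t\zeta. \tag{7.1}$$

Write $S_\ell u=\sigma_\ell*u+R_\ell$. By (4.1) and the location of the support of $R_\ell$,
$$\Big|\iint\zeta u\cdot\partial_tR_\ell\Big|\le C_\zeta\|\nabla u\|^2_{L^2(\{|d|<4K\ell\})}\to0 .$$
Since $\partial_t\sigma_\ell$ is odd,
$$\iint\zeta u\cdot(\partial_t\sigma_\ell*u)=-\frac12\iint u\cdot\mathcal C_\ell u,\qquad\mathcal C_\ell u:=\partial_t\sigma_\ell*(\zeta u)-\zeta\,(\partial_t\sigma_\ell*u).$$
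For smooth $u$ we have $\mathcal C_\ell u\to u\,\partial_t\zeta$ in $L^2$. So (7.1) follows once $\mathcal C_\ell$ is shown to be bounded from $L^2H^1$ to $L^2$, uniformly in $\ell$.

On the support of $\sigma_\ell(y,s)$,
$$\zeta(x-y,t-s)-\zeta(x,t)=-y\cdot\nabla\zeta(x,t)+O(\ell^2).$$
The remainder contributes at most $C_\zeta\|u\|_2$. For the linear term, note that $\int y\,\partial_t\sigma_\ell(y,s)\,dy=0$. We may therefore replace $u(x-y,t-s)$ by $u(x-y,t-s)-u(x,t-s)$, and this term contributes at most $C_\zeta\|\nabla u\|_2$. ∎

**Proof of Theorem 1(i).** We combine penalisation [FS] with retarded mollification [CKN]. Let $\Psi_\epsilon$ be convolution with a smooth probability density supported in $B_\epsilon\times(\epsilon,2\epsilon)$. Functions are extended by zero outside $(0,T)$. On $\mathbb R^3\times(0,T)$ solve
$$\partial_tu-\Delta u+\Psi_\epsilon u\cdot\nabla u+k1_{D^c}u+\nabla\pi=f,\qquad\operatorname{div}u=0,\qquad u(0)=u_0 .$$
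On successive time intervals of length $\epsilon$, this is a linear problem with a known bounded solenoidal drift. So it has a unique solution in the energy class, and
$$\tfrac12\|u(t)\|_2^2+\int_0^t\!\!\int\big(|\nabla u|^2+k1_{D^c}|u|^2\big)=\tfrac12\|u_0\|_2^2+\int_0^t\!\!\int f\cdot u .$$
This gives energy bounds independent of $k$ and $\epsilon$.

Let $k\to\infty$. A subsequence converges weakly to a field $u^\epsilon$ that vanishes outside $D$, and the drifts converge locally uniformly. So $u^\epsilon$ is a Stokes solution with force
$$b^\epsilon=f-\Psi_\epsilon u^\epsilon\cdot\nabla u^\epsilon\in L^2(D).$$
Let $\Pi^\epsilon$ be its pressure functional. By Lemma 11, $u^\epsilon$ satisfies (1.2) with equality, with $\Psi_\epsilon u^\epsilon$ as the transporting velocity.

The forces $b^\epsilon$ are bounded in $L^2L^1$, so Proposition 5(a) holds uniformly in $\epsilon$. By [JS], a subsequence of $u^\epsilon$ converges in $L^2$ to some $u$. By the uniform $L^{10/3}$ bound, $u^\epsilon\to u$ and $\Psi_\epsilon u^\epsilon\to u$ in $L^3$. Thus $u$ is a weak solution, and $\Pi^\epsilon\to\Pi$ pointwise on $\mathcal G_0(Q)$ for each small cylinder $Q$.

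Let $\zeta\in C_c^\infty(Q)$, $g^\epsilon=u^\epsilon\cdot\nabla\zeta$ and $g=u\cdot\nabla\zeta$. Then
$$\Pi^\epsilon(g^\epsilon)-\Pi(g)=\Pi^\epsilon(g^\epsilon-S_\ell g)+(\Pi^\epsilon-\Pi)(S_\ell g)+\Pi(S_\ell g-g).$$
The norms $\|g^\epsilon\|_*$ and the constants in (4.3) are uniformly bounded. So the right side tends to zero as first $\epsilon\to0$ and then $\ell\to0$. Lower semicontinuity now gives (1.2), and the global energy inequality for a.e. $t$.

Finally, let $\phi\in C_c^\infty(\Omega_0)$ be solenoidal. By (F2), it is supported in $\Omega_t$ for small $t$. For such $t$, all the approximations satisfy $|\int(u(t)-u_0)\cdot\phi|\le ct^{1/2}$ with $c$ independent of $k$ and $\epsilon$. Hence so does the limit, for a.e. $t$. By density, $\int u(t)\cdot u_0\to\|u_0\|_2^2$ as $t\to0$ outside a null set. With the energy inequality, this gives $\operatorname{ess\,lim}_{t\to0}\|u(t)-u_0\|_2=0$. ∎

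## 8. Proof of Corollary 2

We show that for every $\delta>0$ the domain is $(\delta,R_0)$-flat for some $R_0$.

*Condition (F2).* In both cases $\|\eta(t)-\eta(s)\|_\infty=o(|t-s|^{1/2})$, uniformly. In case (a) this follows from the Cauchy–Schwarz inequality and absolute continuity of the integral. In case (b) it follows from Agmon's inequality on the surface $\omega$,
$$\|\eta(t)-\eta(s)\|_\infty\le C_\omega\|\eta(t)-\eta(s)\|_{L^2}^{1/2}\|\eta(t)-\eta(s)\|_{W^{2,2}}^{1/2}.$$
Moving points along normal lines shows that $|d(x,t)-d(x,s)|\le2\|\eta(t)-\eta(s)\|_\infty$. This gives (F2).

*Condition (F1).* Work in a finite atlas of $\omega$. On each disc of radius $r$, the function $\eta(t)$ differs by $o(r)$ from an affine function with the same value at the centre, uniformly in the disc and in $t$. In case (a) this follows from uniform continuity of $\nabla\eta$. In case (b), the Sobolev and Poincaré inequalities bound the error by $Cr\|\nabla^2\eta(t)\|_{L^2(\text{disc})}$. This is uniformly $o(r)$, because $\eta([0,T])$ is compact in $W^{2,2}$.

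Vertical distance to a plane bounds orthogonal distance, whatever the slope of the plane. So in tubular coordinates $(y,s)$, the subgraph $\{s<\eta(t,y)\}$ satisfies (F1) with $\delta=o(1)$ as $r\to0$.

Since $\|\eta\|_\infty<L$, on balls of radius $r$ centred on the graph the coordinate map differs by $O(r^2)$ from an affine map with uniformly bounded distortion. Affine maps take slabs to slabs, so (F1) holds for $\Omega_t$. ∎
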